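\documentclass[letterpaper, 11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{bbm}
\usepackage{hyperref}
\usepackage{cleveref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathbbm{1}}
\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\LP}{LP}

\title[When linear programming does not reach the GV bound]{When higher-order linear programming does not reach the Gilbert--Varshamov bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is proved that, for every relative distance in $(0,1/2)$, the higher-order Delsarte linear programs for binary linear codes stay exponentially above the Gilbert--Varshamov bound up to a level proportional to the code length. Since these programs are exact once the level equals the length, the range of levels is optimal up to a constant factor.
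\end{abstract}

\maketitle

\section{Introduction}
The Gilbert--Varshamov bound guarantees binary linear codes of length $n$, relative distance $\delta<1/2$ and size $2^{(1-H(\delta)-o(1))n}$, where $H$ is the binary entropy function, see \cite{gilbert,varshamov}. Whether this exponent is optimal is an old question of coding theory.

The classical upper bounds of McEliece, Rodemich, Rumsey and Welch \cite{mrrw} come from the linear program of Delsarte \cite{delsarte}. Samorodnitsky \cite{sam} showed that the optimum of this program is exponentially larger than the Gilbert--Varshamov bound, see also \cite{navon-sam}. Hence Delsarte's program cannot prove that the bound is tight.

To get past this barrier for linear codes, Coregliano, Jeronimo and Jones \cite{cjj1} and Loyfer and Linial \cite{loyfer-linial} introduced hierarchies of linear programs. Level $\ell$ deals with $\ell$-tuples of codewords, and level one is Delsarte's program. Both hierarchies give the exact size of an optimal linear code at level $n$, see \cite{cjj2}, and dual solutions at higher levels were constructed in \cite{cjjll}. This leaves the question whether a low level can close the gap to the Gilbert--Varshamov bound. To our knowledge, already for $\ell=2$ no asymptotic lower bound on the optimum was known, other than the one supplied by actual codes.

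In this paper we answer the question in the negative. For every $\delta\in(0,1/2)$ there is $\eps>0$ such that no level $\ell\le\eps n$ of either hierarchy gives a bound below $2^{(1-H(\delta)+\eps)n}$, see \Cref{thm:main}. For general sets of forbidden words we also obtain an exponential gap between a linear level and the true optimum, see \Cref{cor:gap}.

One step of the proof adapts a tool from the extension problem for codes over matrix modules. Building on Wood \cite{wood}, Dyshko \cite{dyshko} combines indicator functions of submodules, with the M\"obius function as coefficients, so that they cancel on all cyclic submodules. He then passes to the dual side by the Fourier transform. Level $\ell$ sees a code $C$ only through the indicator function of the matrix module $C^\ell$, so it can be misled by signed combinations of the same kind. We apply the M\"obius combination to random codes through a given subspace, see \Cref{lemma:mobius}. M\"obius inversion also underlies the completeness proof in \cite{cjj2}. At level one our solution is a perturbed distance distribution of a random code, in the spirit of \cite{sam,navon-sam}. Its product form at higher levels resembles the Kirkwood superposition approximation \cite{kirkwood}.

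\section{Preliminaries}
Logarithms are to base $2$. The Hamming weight of $x\in\F^n$ is $\wt(x)$, and $\spn{X}$ is the span of a set or tuple $X$. For a statement $P$, the symbol $[P]$ is $1$ if $P$ holds and $0$ otherwise.

\vspace{1em}
\noindent\textbf{The spectral norm.}
Let $V$ be a finite vector space over $\F$. For $t\in V^*$ put $\chi_t(x)=(-1)^{t(x)}$. We identify $\F^n$ with its dual by the dot product. For $f:V\to\R$ define
\begin{equation*}
\widehat f(t)=\sum_{x\in V}f(x)\chi_t(x)\;,\qquad \|f\|=\frac1{|V|}\sum_{t\in V^*}|\widehat f(t)|\;.
\end{equation*}
The \emph{spectral norm} $\|f\|$ is submultiplicative and does not increase under composition with an affine map. For a subspace $U$ we have $\widehat{\id_U}=|U|\id_{U^\perp}$, so the indicator function of an affine subspace has norm $1$. Also,
\begin{equation}\label{eq:pairing}
\|f\|\le\max|\widehat f|\;,\qquad \Big|\sum_x f(x)g(x)\Big|\le\|f\|\cdot\max|\widehat g|\;.
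\end{equation}
The characters of $V^a$ are indexed by tuples $T\in(V^*)^a$. We write $T\perp U$ if all entries of $T$ vanish on $U$.

\vspace{1em}
\noindent\textbf{The M\"obius function.}
For a subspace $U\subseteq D$ of codimension $c$ put $\eta_D(U)=(-1)^c2^{\binom c2}$. This is the M\"obius function of the subspace lattice, see \cite{rota}. For $W\subseteq D$ with $j=\dim D/W$, the $q$-binomial theorem gives
\begin{gather}
\sum_{W\subseteq U\subseteq D}\eta_D(U)=\sum_{W\subseteq U\subseteq D}\eta_U(W)=[W=D]\;,\label{eq:mobius}\\
\sum_{W\subseteq U\subseteq D}|\eta_D(U)|=\sum_{W\subseteq U\subseteq D}|\eta_U(W)|=\prod_{i=0}^{j-1}(1+2^i)\le2^{j^2}\;.\label{eq:mobius-size}
\end{gather}

\vspace{1em}
\noindent\textbf{The linear programs.}
Let $B\subseteq\F^n\setminus\{0\}$ be a set of forbidden words, and let $A(B)$ be the largest size of a linear code disjoint from $B$. Relative distance $\delta$ corresponds to
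$$B_\delta=\{x\in\F^n\mid 0<\wt(x)<\delta n\}\;.$$
Let $\ell\ge1$. Call a function $f:(\F^n)^\ell\to\R$ \emph{feasible} for $B$ if
\begin{enumerate}
\item[(L1)] $f(X)$ depends only on $\spn X$, and $f(0)=1$;
\item[(L2)] $f(X)=0$ whenever $\spn X\cap B\ne\emptyset$;
\item[(L3)] for all $0\le a\le\ell$, $X'\in(\F^n)^{\ell-a}$ and $T\in(\F^n)^a$,
$$\sum_{X\in(\F^n)^a}f(X,X')\chi_T(X)\ge0\;.$$
\end{enumerate}
The case $a=0$ of (L3) says $f\ge0$, and the case $a=\ell$ says $\widehat f\ge0$. For $1\le a\le\ell$ put
$$v_a(f)=\Big(\sum_{X\in(\F^n)^a}f(X,0)\Big)^{1/a}\;.$$
Let $\LP_\ell(B)$ be the maximum of $\min_a v_a(f)$ over all feasible $f$. If a linear code $C$ avoids $B$, then $\id_{C^\ell}$ is feasible and every $v_a$ equals $|C|$. Thus $A(B)\le\LP_\ell(B)$.

The program of \cite{loyfer-linial} has the constraints (L1)--(L3). The program of \cite{cjj1} keeps only $f(0)=1$, (L2) and the cases $a=0$ and $a=\ell$ of (L3). The resulting bounds on $|C|$ are maxima of $v_1$ or of $v_\ell$. Both programs are usually averaged over permutations of the $n$ coordinates, which does not change their optima. Consequently, a lower bound on $\LP_\ell(B_\delta)$ is a lower bound for level $\ell$ of both hierarchies.

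\section{Feasibility criterion}\label{sec:criterion}
Let $V$ be a vector space over $\F$, let $s>a\ge1$ be integers, and put $k=\dim V-s$. For a subspace $U\subseteq V$ define $\varphi_U:V^a\to\R$ by
$$\varphi_U(X)=2^{-s(\dim(U+\spn X)-\dim U)}\;.$$
This is the average of $\id_{C^a}$, where $C$ is the kernel of a uniformly random linear map $V\to\F^s$ vanishing on $U$.

\begin{lemma}\label{lemma:transform}
Suppose $k-\dim U>a$, and let $T\in(V^*)^a$ have rank $i$. If $T\not\perp U$, then $\widehat\varphi_U(T)=0$. If $T\perp U$, then $\widehat\varphi_U(T)$ depends only on $i$ and $\dim U$, and
$$\tfrac12\le\frac{\widehat\varphi_U(T)}{2^{k(a-i)+i\dim U}}\le2\;.$$
\end{lemma}
\begin{proof}
The function $\varphi_U$ is constant on cosets of $U^a$. This gives the first claim. Passing to $V/U$, which divides the transform by $|U|^a$ and replaces $k$ by $k-\dim U$, reduces the rest to $U=0$.

Let $N=\dim V$. Choose $Q\in(V^*)^s$ and an $a\times s$ matrix $G$ uniformly and independently. Then $\varphi_0(X)=\E\chi_{GQ}(X)$, and hence $\widehat\varphi_0(T)=2^{Na}\Pr(GQ=T)$.

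Let $Z\subseteq\F^a$ be the space of linear relations among the entries of $T$. If $G$ has rank $\rho$, the conditional probability of $GQ=T$ is $2^{-N\rho}$ when the left kernel of $G$ lies in $Z$, and zero otherwise. The number of matrices $G$ with a prescribed left kernel of codimension $\rho$ is $\prod_{m<\rho}(2^s-2^m)$, which lies between $2^{s\rho-1}$ and $2^{s\rho}$. So each subspace of $Z$ of dimension $a-\rho$ contributes to $\widehat\varphi_0(T)$ between $\frac12 2^{k(a-\rho)}$ and $2^{k(a-\rho)}$. There is one such subspace for $\rho=i$, and there are at most $2^{a(\rho-i)}$ for $\rho>i$. Since $k>a$, summing over $\rho$ gives the claim.
\end{proof}

The next identity is the counterpart of \cite{dyshko} (Lemma 1) and is proved by the same cancellation. For $j\le s$ put $\pi_j=\prod_{m<j}(2^s-2^m)$.

\begin{lemma}\label{lemma:mobius}
Let $W\subseteq D\subseteq V$ be subspaces with $j=\dim D/W\le s$. Then for all $X\in V^a$,
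$$\sum_{W\subseteq U\subseteq D}\eta_D(U)\varphi_U(X)=\pi_j\,\varphi_W(X)\,[D\subseteq W+\spn X]\;.$$
\end{lemma}
\begin{proof}
Passing to $V/W$, assume $W=0$. Put $Z=D\cap\spn X$. For $U\subseteq D$ we have $\varphi_U(X)=\varphi_0(X)2^{s\dim(U\cap Z)}$. The last factor counts the linear maps $\F^s\to Z$ with image in $U$. By \cref{eq:mobius}, the total weight of such a map in the sum is $1$ if its image is $D$, and $0$ otherwise. There are $\pi_j$ maps with image $D$ if $Z=D$, and none if $Z\ne D$.
\end{proof}

Call a set $\Sigma\subseteq V$ \emph{$m$-sparse} if every subspace of dimension $j\le m$ contains at most $5j/4$ elements of $\Sigma$. The following closure argument is familiar from sparse random graphs, see \cite{shelah-spencer}.

\begin{lemma}\label{lemma:closure}
Let $\Sigma$ be $7\ell$-sparse and let $\dim W\le\ell$. There is a subspace $\overline W\supseteq W$ of dimension at most $6\ell$ such that every subspace $Y\supseteq\overline W$ with $m=\dim Y/\overline W\le\ell$ contains at most $3m/2$ elements of $\Sigma\setminus\overline W$.
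\end{lemma}
\begin{proof}
Start with $\overline W=W$. As long as some $Y$ violates the condition, replace $\overline W$ by $Y$. At every stage $|\Sigma\cap\overline W|\ge\frac32(\dim\overline W-\dim W)$. If $\dim\overline W\le6\ell$ before a step, then $\dim\overline W\le7\ell$ after it. Sparsity then gives $\frac32(\dim\overline W-\ell)\le\frac54\dim\overline W$, so again $\dim\overline W\le6\ell$. Each step increases the dimension, so the process stops.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $V\subseteq\F^n$ be a linear code and let $h:V\to[-1,1]$ be equal to $-1$ on $B\cap V$. Suppose that the support $\Sigma$ of $h$ is $7\ell$-sparse and that $\max|\widehat h|\le M$, where $M\ge1$. Let $s$ be an integer such that
$$s\ge21\ell+\tfrac32\log M\;,\qquad k=\dim V-s>2\ell\;.$$
Then $\LP_\ell(B)\ge2^{k-2}$.
\end{proposition}
\begin{proof}
Sparsity implies $h(0)=0$. Define
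$$f(X)=2^{-s\dim\spn X}\prod_{x\in\spn X}(1+h(x))\quad\text{for }X\in V^\ell\;,$$
and $f=0$ outside $V^\ell$. Then (L1) and (L2) hold, and $f\ge0$. It remains to check (L3) for $a\ge1$, $X'\in V^{\ell-a}$ and $T\in(V^*)^a$. Put $W=\spn{X'}$. We will prove that
\begin{equation}\label{eq:goal}
\sum_{X\in V^a}f(X,X')\chi_T(X)\ge\tfrac12f(0,X')\,\widehat\varphi_W(T)\;.
\end{equation}
By \Cref{lemma:transform} the right-hand side is nonnegative, which gives (L3). For $X'=0$ and $T=0$ it is at least $2^{ka-2}$, which gives $v_a(f)\ge2^{k-2}$.

\emph{Expansion.} For $I\subseteq V\setminus W$ write $h^I=\prod_{x\in I}h(x)$, $D_I=W+\spn I$ and $j(I)=\dim D_I/W$. For $D\supseteq W$ with $j=\dim D/W\le a$ put
$$\psi_D=\pi_j^{-1}\sum_{W\subseteq U\subseteq D}\eta_D(U)\varphi_U\;.$$
Expanding the product over $(W+\spn X)\setminus W$ and using \Cref{lemma:mobius},
\begin{equation*}
f(X,X')=f(0,X')\Big(\varphi_W(X)+\sum_{I:\,1\le j(I)\le a}h^I\psi_{D_I}(X)\Big)\;.
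\end{equation*}
All subspaces $U$ occurring here have dimension at most $\ell$, so \Cref{lemma:transform} applies to them. If $T\not\perp W$, both sides of \cref{eq:goal} vanish. Assume $T\perp W$ and put $\tau=\widehat\varphi_W(T)>0$. We must show that
\begin{equation}\label{eq:error}
\Big|\sum_{I:\,1\le j(I)\le a}h^I\,\widehat\psi_{D_I}(T)\Big|\le\frac\tau2\;.
\end{equation}
By \Cref{lemma:transform} there are numbers $c_0,\dots,c_a$ such that for all $U\supseteq W$ with $u=\dim U/W\le a$,
\begin{equation}\label{eq:cu}
\widehat\varphi_U(T)=c_u\,[T\perp U]\;,\qquad0\le c_u\le4\cdot2^{u\ell}\tau\;.
\end{equation}

\emph{Patterns.} Take $\overline W$ from \Cref{lemma:closure}. A \emph{pattern} is a triple $(m,I_0,P)$, where $0\le m\le\ell$, $I_0\subseteq(\Sigma\cap\overline W)\setminus W$, and $P\subseteq(\F^m\setminus\{0\})\times\overline W$ is a set of at most $3m/2$ pairs that contains $(e_1,0),\dots,(e_m,0)$. Here $e_1,\dots,e_m$ is the standard basis. A pattern and a tuple $x\in V^m$ that is linearly independent modulo $\overline W$ determine the set
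$$I=I_0\cup\{z\cdot x+y\mid(z,y)\in P\}\;,\qquad z\cdot x=z_1x_1+\dots+z_mx_m\;.$$
The listed elements are distinct. Let $Y\subseteq\overline W$ be spanned by $W$, $I_0$ and the second entries of the pairs in $P$. Then $D_I=Y\oplus\spn x$. Hence $j(I)=m+\dim Y/W$ depends only on the pattern, and we call it the \emph{rank} of the pattern.

Only sets $I\subseteq\Sigma$ contribute to \cref{eq:error}. By \Cref{lemma:closure}, each of them arises in this way exactly once for every ordered basis $x$ of $(\overline W+\spn I)/\overline W$ chosen from $I\setminus\overline W$. The number $b\ge1$ of these bases is determined by $P$. So the sum in \cref{eq:error} equals
$$\sum_{(m,I_0,P)}\frac{h^{I_0}}b\,S(m,I_0,P)\;,$$
taken over the patterns of rank $1,\dots,a$, where
$$S(m,I_0,P)=\sum_{x\in V^m\text{ independent mod }\overline W}\widehat\psi_{Y+\spn x}(T)\prod_{(z,y)\in P}h(z\cdot x+y)\;.$$

\emph{One pattern.} Fix a pattern of rank $j$, so $m\le j\le\ell$. We bound the spectral norms of the factors in $S$ as functions of $x\in V^m$.

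By \cref{eq:mobius}, the indicator function of independence modulo $\overline W$ is
$$\sum_{U\subseteq\F^m}\eta_U(0)\,[z\cdot x\in\overline W\text{ for all }z\in U]\;.$$
By \cref{eq:mobius-size}, its norm is at most $2^{j\ell}$.

For independent $x$, the map $(y,z)\mapsto y+z\cdot x$ identifies $Y\oplus\F^m$ with $Y+\spn x$. Thus, by \cref{eq:cu},
$$\widehat\psi_{Y+\spn x}(T)=\pi_j^{-1}\sum_{W\subseteq U\subseteq Y\oplus\F^m}\eta_{Y\oplus\F^m}(U)\,c_{\dim U/W}\,[T\perp\{y+z\cdot x\mid(y,z)\in U\}]\;.$$
Use the right-hand side to extend this function to all $x\in V^m$. Each bracket defines an affine subspace of $V^m$ or the empty set, and $\pi_j\ge2^{sj-1}$. So the norm is at most $8\cdot2^{(2\ell-s)j}\tau$.

The factors of the product with $(z,y)=(e_i,0)$ give $h(x_1)\cdots h(x_m)$, whose Fourier transform is bounded by $M^m$. Each of the other $|P|-m$ factors has norm at most $\|h\|\le M$. Now \cref{eq:pairing} and $|P|\le3j/2$ yield
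$$|S(m,I_0,P)|\le8\big(2^{3\ell-s}M^{3/2}\big)^j\tau\;.$$

\emph{Summation.} For a pattern of rank $j\ge1$ there are at most $j+1$ choices of $m$. There are at most $2^{8\ell}$ choices of $I_0$, because $|\Sigma\cap\overline W|\le\frac54\cdot6\ell$. There are at most $(2^{7\ell}+1)^{m/2}\le2^{4\ell j}$ choices of $P$. In total there are at most $2^{13\ell j}$ patterns of rank $j$. Since $|h^{I_0}|\le1$, the left-hand side of \cref{eq:error} is at most
$$8\tau\sum_{j\ge1}\big(2^{16\ell-s}M^{3/2}\big)^j\le8\tau\sum_{j\ge1}32^{-j}<\frac\tau2\;.\qedhere$$
\end{proof}

\section{Words of small weight}\label{sec:ball}
Fix $\delta\in(0,1/2)$, and put $H=H(\delta)$ and $R=\delta/(1-\delta)$. Note that
\begin{equation}\label{eq:volume}
\sum_{x\in\F^n}R^{\wt(x)-\delta n}=(1+R)^nR^{-\delta n}=2^{Hn}\;.
\end{equation}
In particular, the ball $O=B_\delta\cup\{0\}$ has at most $2^{Hn}$ elements. We first cancel its large Fourier coefficients by a bounded correction on a thin shell.

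\begin{lemma}\label{lemma:filter}
Let $0<\gamma<1/2-\delta$. There is $c>0$ such that for all large $n$ there is a function $h:\F^n\to[-1,1]$ with the following properties:
\begin{enumerate}
\item[(a)] $h(0)=0$, $h=-1$ on $B_\delta$, and $h(x)=0$ if $\wt(x)>(\delta+\gamma)n$;
\item[(b)] $\sum_xh(x)^2\le2^{Hn+1}$;
\item[(c)] $\max|\widehat h|\le2^{(H-c)n}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\delta'=\delta+\gamma$ and fix $\lambda$ with $\delta'/(1-\delta')<\lambda<1$. Then $R<\lambda$ and $\theta=\delta'/\lambda+(1-\delta')\lambda<1$. Let $\sigma$ be the uniform probability measure on the $n$ unit vectors, so $\widehat\sigma(t)=1-2\wt(t)/n$. For $i\le\gamma n/2$ we have
\begin{equation}\label{eq:walk}
0\le(\id_O*\sigma^{*i})(x)\le\theta^i\lambda^{\wt(x)-\delta n}\;.
\end{equation}
Indeed, the middle term is the probability that the random walk from $x$ is in $O$ after $i$ steps. It vanishes if $\wt(x)\ge(\delta+\gamma/2)n$. Otherwise the walk stays at weights at most $\delta'n$, where each step multiplies the expectation of $\lambda^{\wt}$ by at most $\theta$. It remains to use $\id_O\le\lambda^{\wt-\delta n}$.

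Fix $\alpha\in(0,1/5)$ with $(2e/\alpha)^\alpha<\theta^{-1/2}$. Put $K=\lfloor\gamma n/4\rfloor$ and $L=\lceil\alpha K\rceil$, and consider the standard amplification polynomial
$$p(z)=\sum_{i<L}\binom Ki(1-z)^iz^{K-i}\;.$$
For $z\in[0,1]$, the number $1-p(z)$ is the probability of at least $L$ successes in $K$ trials with success probability $1-z$. Hence
\begin{equation}\label{eq:poly}
0\le1-p(z)\le\min\{1,(e(1-z)/\alpha)^L\}\;.
\end{equation}
For large $n$, all monomials of $p$ have degree between $3K/4$ and $K$. The absolute values of the coefficients sum to at most $(2e/\alpha)^L\le\theta^{-K/2}$.

Let $g=\id_O*p(\sigma*\sigma)$, where powers are convolution powers. By \cref{eq:walk},
$$|g(x)|\le\theta^K\lambda^{\wt(x)-\delta n}\;.$$
So $|g|\le1$ outside $O$, and $\sum_{x\in O}|g(x)|\le\theta^K2^{Hn}$ by \cref{eq:volume}. Also, $g$ vanishes at weights above $\delta'n$. Define
$$h=(g-\id_O)-g\id_O+\id_{\{0\}}\;.$$
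Then $h=g$ outside $O$, the values of $h$ lie in $[-1,1]$, and (a) holds. Since $\widehat g=p(\widehat\sigma^2)\widehat{\id_O}$, Parseval's identity and \cref{eq:poly} give $\sum g^2\le|O|$. This proves (b).

For (c) note that
$$|\widehat h(t)|\le\big(1-p(\widehat\sigma(t)^2)\big)\,|\widehat{\id_O}(t)|+\theta^K2^{Hn}+1\;.$$
Put $w=\min\{\wt(t),n-\wt(t)\}$. If $w\le\alpha n/(8e)$, then $1-\widehat\sigma(t)^2\le\alpha/(2e)$, and the first term is at most $2^{Hn-L}$ by \cref{eq:poly}. For the other $t$ consider
$$\sum_x\chi_t(x)\zeta^{\wt(x)}=(1-\zeta)^{\wt(t)}(1+\zeta)^{n-\wt(t)}\;.$$
On the circle $|\zeta|=R$ its modulus is at most $(1+R)^n\theta_1^w$, where $\theta_1=(1+R^2)/(1+R)^2<1$. Cauchy's estimate for the coefficients of degree below $\delta n$, together with \cref{eq:volume}, gives $|\widehat{\id_O}(t)|\le n2^{Hn}\theta_1^w$. As $K$, $L$ and, in the second case, $w$ are bounded below by positive multiples of $n$, (c) follows.
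\end{proof}

For the rest of the section let $0<\beta<H$ and $r=\lceil(H-\beta)n\rceil$, and let $V$ be the kernel of a uniformly random $r\times n$ matrix. Any $j$ linearly independent words all lie in $V$ with probability $2^{-rj}$.

The next proof adapts the potential function argument of \cite{ghsz}, see also \cite{li-wootters}.

\begin{lemma}\label{lemma:restriction}
Let $h$ and $c$ be as in \Cref{lemma:filter}, and let $\beta\le2c$. With probability at least $3/4$, for all $t\in\F^n$,
$$\Big|\sum_{x\in V}h(x)\chi_t(x)\Big|\le(n+16)\,2^{\beta n/2}\;.$$
\end{lemma}
\begin{proof}
Let $y_1,\dots,y_r$ be the rows of the matrix. Put $F_0=\widehat h$ and $F_i(t)=F_{i-1}(t)+F_{i-1}(t+y_i)$. The sum to be estimated equals $2^{-r}F_r(t)$. For $\mu=\pm2^{-(Hn+r)/2}$ define
$$\Phi_i=2^{-n}\sum_te^{\mu F_i(t)}\;.$$
Each $F_i$ has mean zero because $h(0)=0$, so $\Phi_i\ge1$. By (c) we have $|\mu\widehat h|\le1$. Since $e^u\le1+u+u^2$ for $|u|\le1$, Parseval's identity and (b) give $\Phi_0\le1+2^{1-r}$.

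The conditional expectation of $\Phi_i$, given $y_1,\dots,y_{i-1}$, is $\Phi_{i-1}^2$. By Jensen's inequality, $\E\ln\Phi_r\le2^r\ln\Phi_0\le2$. By Markov's inequality, with probability at least $3/4$ we have $\ln\Phi_r\le16$ for both signs of $\mu$. In that case $|\mu F_r(t)|\le n+16$ for all $t$, and $2^{-r}/|\mu|\le2^{\beta n/2}$.
\end{proof}

The number of words of small weight in a subspace is also the central quantity in \cite{ghk}. Here it is needed above the Gilbert--Varshamov rate and in dimensions proportional to $n$.

\begin{lemma}\label{lemma:sparse}
There is $\gamma\in(0,\min\{H,1/2-\delta\})$ with the following property. For every fixed $\beta\in(0,\gamma]$, with probability tending to $1$, the set of nonzero words of $V$ of weight at most $(\delta+\gamma)n$ is $\gamma n$-sparse.
\end{lemma}
\begin{proof}
Put $\rho=1-2\delta$ and fix an integer $q\ge5$ with $\log(1+\rho^q)\le(1-H)/2$. Call a nonzero word \emph{light} if its weight is at most $(\delta+\gamma)n$. The number of light words is at most $Z=(1+R)^nR^{-(\delta+\gamma)n}$. By \cref{eq:volume},
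$$Z2^{-r}\le2^{\kappa n}\;,\qquad\kappa=\gamma(1+\log(1/R))\;.$$
We exclude three events. Each exclusion works once $\gamma$ is small enough in terms of $\delta$.

First, $V$ contains a nonzero word of weight at most $\delta n/2$ with probability at most $2^{H(\delta/2)n-r}$. This tends to $0$.

Second, suppose that the first event fails and that $V$ contains a linearly dependent set of fewer than $q$ light words. A minimal such set consists of independent words $x_1,\dots,x_{m-1}$ and their sum, where $3\le m<q$. The word $y=x_2+\dots+x_{m-1}$ has weight greater than $\delta n/2$. Given $y$, the number of $x_1$ for which $x_1$ and $x_1+y$ are light is at most
$$R^{-(\delta+\gamma)n}\sum_xR^{(\wt(x)+\wt(x+y))/2}=Z\theta_0^{\wt(y)}\;,\qquad\theta_0=\frac{2\sqrt R}{1+R}<1\;.$$
So the second event has probability at most $q2^{q\kappa n}\theta_0^{\delta n/2}$, which tends to $0$.

Third, for a set $I$ of words let $\nu(I)=|I|-\dim\spn I$. Suppose that $V$ contains a set $I$ of $m\le2\gamma n$ light words such that
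\begin{equation}\label{eq:balanced}
\nu=\nu(I)\ge1\;,\qquad m\le2q\nu\;,\qquad|J|\ge q\nu(J)\text{ for all }J\subseteq I\;.
\end{equation}
Order $I$, and let $D\subseteq\F^m$ be the space of linear relations among its elements. Then $\dim D=\nu$. Edmonds' theorem \cite{edmonds} says that a matroid on $I$ with rank function $\operatorname{rk}$ has $q$ disjoint bases if $|J|\ge q(\operatorname{rk}(I)-\operatorname{rk}(I\setminus J))$ for all $J\subseteq I$. For the matroid of the code $D$, the difference of ranks equals $\nu(J)$. Hence $D$ has $q$ disjoint information sets. Discarding the other coordinates and applying H\"older's inequality, we get
$$\sum_{z\in D}\rho^{\wt(z)}\le(1+\rho^q)^\nu\;.$$
If an $m$-tuple of words satisfies the relations in $D$, then the $n$ columns of the corresponding matrix lie in $D^\perp$. By the MacWilliams identity, the number of such tuples of light words is at most
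\begin{align*}
R^{-(\delta+\gamma)nm}\Big(\sum_{y\in D^\perp}R^{\wt(y)}\Big)^n&=Z^m\Big(2^{-\nu}\sum_{z\in D}\rho^{\wt(z)}\Big)^n\\
&\le Z^m2^{-\nu(1+H)n/2}\;.
\end{align*}
A tuple whose space of relations is exactly $D$ lies in $V$ with probability $2^{-r(m-\nu)}$. There are at most $2^{m\nu}$ choices of $D$, and $r\le Hn$ for large $n$. So for given $m$ and $\nu$ the probability is at most
$$2^{m\nu+\kappa nm-\nu(1-H)n/2}\le2^{-\nu n((1-H)/2-2\gamma-2q\kappa)}\;.$$
The sum over $m\le n$ and $\nu\ge1$ tends to $0$.

Assume that none of the three events occurs. We claim that $\nu(J)\le|J|/q$ for every set $J\subseteq V$ of light words with $\dim\spn J\le\gamma n$. Take a minimal counterexample $J$ and delete one element to get a set $I$. Then $\nu(J)\le\nu(I)+1$. If $\nu(I)=0$, then $J$ is dependent and $|J|<q$, which is excluded. If $\nu(I)\ge1$, then $|I|<q\nu(J)\le2q\nu(I)$. By minimality $I$ satisfies \cref{eq:balanced}, and $|I|\le2\dim\spn I\le2\gamma n$. This is excluded as well. The claim gives $|J|\le\frac q{q-1}\dim\spn J\le\frac54\dim\spn J$.
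\end{proof}

\section{Main result}
The completeness theorem of \cite{cjj2} has the following form in our notation.

\begin{theorem}[see \cite{cjj2}]\label{thm:complete}
If $\ell\ge n$, then $\LP_\ell(B_\delta)=A(B_\delta)$.
\end{theorem}

At levels up to a small multiple of $n$ we have the following lower bound.

\begin{theorem}\label{thm:main}
For every $\delta\in(0,1/2)$ there is $\eps>0$ such that for all sufficiently large $n$ and all $1\le\ell\le\eps n$,
$$\LP_\ell(B_\delta)\ge2^{(1-H(\delta)+\eps)n}\;.$$
In particular, no dual solution of level $o(n)$, in either of the hierarchies of \cite{cjj1} and \cite{loyfer-linial}, proves that the Gilbert--Varshamov bound is asymptotically tight for binary linear codes.
\end{theorem}
\begin{proof}
Take $\gamma$ from \Cref{lemma:sparse}, and then $c$ and $h$ from \Cref{lemma:filter}. Put $\beta=\min\{\gamma,2c\}$ and $\eps=\beta/200$. For large $n$ there is a code $V$ that satisfies the conclusions of both \Cref{lemma:restriction} and \Cref{lemma:sparse}. Its dimension is at least $(1-H+\beta)n-1$.

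The restriction of $h$ to $V$ equals $-1$ on $B_\delta\cap V$. Its support is $7\ell$-sparse, since $7\ell\le\gamma n$. Its Fourier transform on $V$ is bounded by $M=(n+16)2^{\beta n/2}$. Put $s=\lceil21\ell+\frac32\log M\rceil$. Then
\begin{align*}
k=\dim V-s&\ge(1-H+\beta/4-21\eps)n-O(\log n)\\
&=(1-H+29\eps)n-O(\log n)\;.
\end{align*}
For large $n$ we have $k>2\ell$ and $k-2\ge(1-H+\eps)n$, so \Cref{prop:criterion} gives the inequality. The last statement follows by weak duality.
\end{proof}

\begin{corollary}\label{cor:level}
Suppose that $A(B_\delta)=2^{(1-H(\delta)+o(1))n}$. Then for large $n$ the least level $\ell$ with $\LP_\ell(B_\delta)\le2^{\eps n/2}A(B_\delta)$ lies between $\eps n$ and $n$.
\end{corollary}
\begin{proof}
Combine \Cref{thm:complete} and \Cref{thm:main}.
\end{proof}

For other sets of forbidden words the true optimum can be estimated, and the gap needs no hypothesis.

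\begin{corollary}\label{cor:gap}
For all large $n$ there is a set $B\subseteq\F^n\setminus\{0\}$ such that $\LP_\ell(B)\ge2^{n/300}A(B)$ for all $1\le\ell\le n/1000$.
\end{corollary}
\begin{proof}
Choose $L=2^{\lfloor n/10\rfloor}$ points of $\F^n$ and $L$ signs, all uniformly and independently. Suppose that some subspace of dimension at most $n/4$ violates sparsity, with points counted with multiplicity. Then for some $0\le j\le n/4$ there are $j$ points whose span contains $m=\lfloor j/4\rfloor+1$ further points. For given $j$ this has probability at most $L^{j+m}2^{(j-n)m}\le2^{-mn/4}$. So with probability tending to $1$ the points are distinct and nonzero, and they form an $n/4$-sparse set.

Let $h$ take the chosen signs at these points and vanish elsewhere, and put $B=h^{-1}(-1)$. By Hoeffding's inequality, $\max|\widehat h|\le2\sqrt{nL}$ with probability tending to $1$. \Cref{prop:criterion} with $V=\F^n$ gives
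$$\log\LP_\ell(B)\ge0.925n-21\ell-O(\log n)\ge0.904n-O(\log n)\;.$$
A fixed subspace of codimension $d$ avoids $B$ with probability at most $\exp(-L2^{-d-1})$, and there are at most $2^{n^2}$ subspaces. Take the largest $d$ with $L2^{-d-1}\ge n^2$. The union bound shows that $\log A(B)\le0.9n+O(\log n)$ with probability tending to $1$.
\end{proof}

\begin{remark}
The constant $\eps$ in \Cref{thm:main} is small and has not been optimized. For $\ell=1$ the explicit lower bound of \cite{sam} is stronger. Our argument does not decide whether a fixed level $\ell\ge2$ has a smaller exponent than Delsarte's program.
\end{remark}

\begin{remark}
The function constructed in \Cref{prop:criterion} is a signed combination of indicator functions $\id_{C^\ell}$, and the codes $C$ in it may contain forbidden words. Therefore \Cref{thm:main} does not produce codes above the Gilbert--Varshamov bound. It also makes no claim about semidefinite hierarchies, whose constraints are not of the form (L3).
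\end{remark}

\end{document}
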